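# The Brauer group of the moduli stack of stable curves over an arbitrary base

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\mathrm{Br}(\overline{\mathcal M}_{g,n,S})=\mathrm{Br}(S)$ for every scheme $S$ and all $(g,n)$ with $2g-2+n>0$. This settles the cases left open by Bartling and Ito, and includes the $p$-primary part in characteristic $p$. We also determine the Picard scheme of $\overline{\mathcal M}_{g,n}$ in characteristic 2.

## 1. Results

Throughout, $2g-2+n>0$ and $\mathrm{Br}(-)=H^2_{\text{ét}}(-,\mathbb G_m)_{\rm tors}$.

**Previous results.** Bartling and Ito [BI] proved that $\mathrm{Br}(\overline{\mathcal M}_{g,n,\mathbb Z})=\mathrm{Br}(\overline{\mathcal M}_{g,n,\overline{\mathbb Q}})=0$ if $g=0$, if $g\ge4$, if $n=0$, or if $g=1$ and $n\le6$. They build on work of Antieau–Meier, Di Lorenzo–Pirisi, Harer and Korkmaz–Stipsicz. They left open the cases $(1,n)$ with $n\geq 7$, and $(2,n)$, $(3,n)$ with $n\ge1$. The computations in positive characteristic that I know of concern small genus or torsion prime to the characteristic; see [AM], [DP] and [BI, §4].

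Fringuelli and Viviani [FV] proved that the Picard scheme of $\overline{\mathcal M}_{g,n,S}$ is the constant tautological lattice $\Lambda=\Lambda_{g,n}$, provided that $2$ is invertible on $S$ or $g\le5$.

**Theorem A.** *For every $(g,n)$ and every scheme $S$, pullback is an isomorphism*
$$\mathrm{Br}(S)\xrightarrow{\ \sim\ }\mathrm{Br}(\overline{\mathcal M}_{g,n,S}).$$
*In particular, the Brauer group of $\overline{\mathcal M}_{g,n}$ vanishes over $\mathbb Z$, over every finite field, and over every separably closed field.*

**Theorem B.** *For every $(g,n)$ and over every field,*
$$H^0(\overline{\mathcal M}_{g,n},\Omega^q)=0\quad(1\le q\le4),\qquad H^1(\overline{\mathcal M}_{g,n},\mathcal O)=H^2(\overline{\mathcal M}_{g,n},\mathcal O)=0.$$
*The Picard scheme of $\overline{\mathcal M}_{g,n}$ over $\mathbb Z$ is the constant group scheme $\Lambda$.*

The vanishing statements of Theorem B are known in characteristic zero. Its last assertion removes the restriction in [FV].

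Section 2 treats torsion prime to the characteristic, using mapping class groups. For $p$-torsion we restrict to the boundary, following Arbarello and Cornalba [AC]. We replace their topological input by coherent vanishing theorems (§§3–5), and conclude in §6. Sections 7 and 8 pass to general bases.

### Notation and quoted results

Let $\Delta\subset\overline{\mathcal M}_{g,n}$ be the boundary and $b$ its number of irreducible components. Let $\mathbb E$ be the Hodge bundle and $\lambda=\det\mathbb E$. The free abelian group $\Lambda$ is generated by $\lambda$, the $\psi_i$ and the boundary divisors. Its rank is
$$\rho=b\quad(g=1),\qquad \rho=b+n\quad(g=2),\qquad \rho=b+n+1\quad(g\ge3).$$
The letter $k$ denotes an algebraically closed field. We use the following results.

**(F1)** [FV, §5]. The stack $\overline{\mathcal M}_{g,n,k}$ is simply connected. Its Picard group is $\Lambda$ if $\operatorname{char}k=0$. It is the direct sum of $\Lambda$ and a finite $p$-group if $\operatorname{char}k=p$.

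**(F2)** [AM, Prop. 2.5], [Č]. For a regular noetherian Deligne–Mumford stack, $H^2(-,\mathbb G_m)$ is torsion, and restriction to a dense open substack is injective. For a regular noetherian scheme, removing a closed subset of codimension at least 2 does not change the Brauer group. Smooth projective rational $k$-varieties, such as $\overline{\mathcal M}_{0,n,k}$, therefore have trivial Brauer group.

**(F3)** [K, Thm. 0.4]. For $g\geq2$, the class $\psi$ on $\overline{\mathcal M}_{g,1,k}$ is nef. It is big on every subvariety not contained in the boundary.

**(F4)** [L, Thm. 3.2]. Let $Z$ be a smooth projective variety of dimension $d\ge2$ in characteristic $p$, with a nef and big divisor $H$. If all Frobenius pullbacks of a rank two bundle $V$ are slope semistable with respect to $H^{d-1}$, then $(4c_2(V)-c_1(V)^2)H^{d-2}\ge0$.

We also use smooth and proper base change and Grothendieck's existence theorem for stacks.

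## 2. Torsion prime to the characteristic

**Proposition 2.1.** *If $\ell\ne\operatorname{char}k$ is prime, then $\mathrm{Br}(\overline{\mathcal M}_{g,n,k})[\ell]=0$.*

*Proof.* Let $X$ be the complex orbifold $\overline{\mathcal M}_{g,n}$, and write $h^i(-)=\dim H^i(-,\mathbb F_\ell)$. By the Kummer sequence, (F1), base change and the comparison theorem, the assertion is equivalent to $h^2(X)\le\rho$. For $g=0$ or $n=0$, this holds by [BI].

Assume $g,n\ge1$. Let $\Gamma$ be the pure mapping class group, so that $\mathcal M_{g,n}\simeq B\Gamma$.

*The case $n=1$.* Let $I$ be the image of $H^2(X,\mathbb F_\ell)$ in $H^2(\Gamma,\mathbb F_\ell)$. Since $h^1(X)=0$, the Gysin sequence gives
$$h^2(X)=b-h^1(\Gamma)+\dim I.$$

We bound $I$ using Wajnryb's presentation, as Pitsch and Korkmaz–Stipsicz did for $H_2(\Gamma)$. Take the presentation [W] for a surface with one boundary component and kill the boundary twist. This expresses $\Gamma$ as $A/R$, where:

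- $A$ is the Artin group of a tree, with generators mapping to Dehn twists.
- Adjacent generators satisfy the braid relation. Nonadjacent generators commute, and map to twists about disjoint, nonisotopic curves.
- $R$ is normally generated by $r=\min(g,3)$ elements: the boundary twist, a chain relator if $g\ge2$, and a lantern relator if $g\ge3$.

Consider the central extension of $\Gamma$ given by $\alpha\in I$. Pinching two disjoint curves gives a map from a bidisc to $X$. Away from the coordinate axes, it induces the homomorphism $\mathbb Z^2\to\Gamma$ given by the two twists. As $\alpha$ extends over the bidisc, it vanishes on $\mathbb Z^2$. Thus any lifts of nonadjacent generators commute.

A braid relation between two lifts can be enforced by multiplying either lift by a central element. Since the graph is a tree, all braid relations can be enforced simultaneously. Hence $\alpha$ pulls back to zero on $A$.

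We have $h^1(A)=1$ and $\dim H^1(R,\mathbb F_\ell)^A\le r$. The five-term exact sequence gives $\dim I\le r-1+h^1(\Gamma)$. Therefore $h^2(X)\le b+r-1=\rho$.

*From $n$ to $n+1$.* Let $X^\circ\subset X$ be the locus of curves with at most one node, and $\pi:C^\circ\to X^\circ$ its universal curve. Both $X^\circ\subset X$ and $C^\circ\subset X'=\overline{\mathcal M}_{g,n+1}$ have complements of complex codimension at least 2. Removing these does not change $H^2$, so
$$h^2(X')\le h^2(X)+\dim H^1(X^\circ,R^1\pi_*\mathbb F_\ell)+\dim H^0(X^\circ,R^2\pi_*\mathbb F_\ell).$$
The kernel of the trace $R^2\pi_*\mathbb F_\ell\to\mathbb F_\ell$ is a sum of rank one local systems on the $b-1$ separating divisors. So the last term is at most $b$.

Let $V$ be the first cohomology of a smooth fibre, and $\iota:\mathcal M_{g,n}\to X^\circ$ the inclusion. By Picard–Lefschetz, $R^1\pi_*\mathbb F_\ell=\iota_*V$. Hence its $H^1$ embeds in $H^1(\Gamma,V)$. Classes in the image vanish on punctured discs transverse to $\Delta$. They are therefore represented by cocycles $f$ with $f(T)\in(T-1)V$ for every Dehn twist $T$.

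The group $\Gamma$ is generated by $N$ Dehn twists, where $N=2g+n$ for $g\ge2$ and $N=n+1$ for $g=1$; see [FM, §4.4] and [G]. Since $\dim(T-1)V\le1$, these cocycles form a space of dimension at most $N$. This space contains the coboundaries, which have dimension $2g$ because $V^\Gamma=0$. Thus
$$h^2(X')\le h^2(X)+N-2g+b.$$
The stack $X'$ has $2b-1+n$ boundary divisors, so $\rho(X')-\rho(X)=N-2g+b$. This completes the induction. ∎

## 3. Slopes on the universal curve

In §§3–6 we work over $k$ of characteristic $p>0$.

Let $g\ge2$, let $\pi:Y=\overline{\mathcal M}_{g,1}\to\overline{\mathcal M}_g$ be the universal curve, and put $d=3g-2$. Then $\psi=\omega_\pi$. The boundary class of $Y$ is $\delta=\delta_0+\dots+\delta_{g-1}$, the pullback of the boundary of $\overline{\mathcal M}_g$. Here $\Delta_0$ is the nonseparating divisor. For $i\geq1$, the divisor $\Delta_i$ is the image of $\overline{\mathcal M}_{i,1}\times\overline{\mathcal M}_{g-i,2}$, with unmarked part of genus $i$.

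For divisor classes on $Y$, put
$$\deg L=\frac{L\psi^{d-1}}{\psi^d},\qquad (L,L')=\frac{LL'\psi^{d-2}}{\psi^d}.$$
We also use this normalized degree on $\overline{\mathcal M}_{1,1}$. By (F3), effective divisors have nonnegative degree. By the Hodge index theorem, applied on an alteration, the pairing is negative semidefinite on classes of degree zero. Define
$$u(L)=\frac{(\delta_0,L)}{12g},\qquad j(L)=\frac{(\delta_1,L)}g,\qquad x(L)=\deg L-u(L)-j(L).$$

**Lemma 3.1.** *These functions vanish on $\delta_i$ for $i\ge2$. Their other values are:*

| $L$ | $\deg$ | $u$ | $j$ | $x$ |
|---|---|---|---|---|
| $\psi$ | $1$ | $1$ | $0$ | $0$ |
| $\lambda$ | $g(g+4)/5$ | $(g-1)(g+3)/5$ | $1$ | $2(g-1)/5$ |
| $\delta_0$ | $12g$ | $8(g-1)$ | $12$ | $4(g-1)$ |
| $\delta_1$ | $0$ | $1$ | $-1$ | $0$ |

*Proof.* These intersection numbers are independent of the characteristic. We have $\psi^d=1/(24^gg!)$, and the degrees of $\lambda$ and $\delta_0$ were computed by Pandharipande [P]. His formulas also hold for $g=1$. For dimension reasons, $\delta_1\psi^{d-1}=0$, and $\delta_i\psi^{d-2}=0$ for $i\geq2$.

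The value of $\psi^d$ gives $j(L)=24\int_{\overline{\mathcal M}_{1,1}\times\{\rm pt\}}L$. This yields the $j$ column, and $u(\delta_1)$ by symmetry.

Let $\xi:\overline{\mathcal M}_{g-1,3}\to Y$ glue the points 2 and 3. Then
$$u(L)=24^{g-1}(g-1)!\int\xi^*L\cdot\psi_1^{3g-4}.$$
The string equation gives $u(\psi)$ and $u(\lambda)$. Finally, $\xi^*\delta_0$ is $\delta_0-\psi_2-\psi_3$ plus the divisors separating 2 from 3. Those divisors contribute zero for dimension reasons. The string and dilaton equations give $u(\delta_0)=12(g-1)-2(2g-2)$. ∎

Set $\eta=12g\psi-\delta_0-12\delta_1$, so that $(\eta,L)=12g\,x(L)$. The classes $\psi,\eta,\delta_1$ are mutually orthogonal, with squares $1$, $-48g(g-1)$ and $-g$. The Hodge index theorem gives
$$(L,L)\le(\deg L)^2-\frac{3g}{g-1}x(L)^2-g\,j(L)^2.\tag{1}$$

Write $\Omega_{\log}=\Omega^1(\log\Delta)$ on any moduli stack of stable curves. On $\overline{\mathcal M}_g$, Kodaira–Spencer identifies it with $\pi_*\omega_\pi^2$. Putting $Q=\pi^*\pi_*\omega_\pi^2$, we get an exact sequence on $Y$:
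$$0\to Q\to\Omega_{\log}\to\omega_\pi\to0.\tag{2}$$

**Lemma 3.2.** *Let $G$ be a tensor product of $s$ bundles on $Y$, each equal to $\omega_\pi$, $\mathbb E$ or $Q$.*

1. *Every nonzero subsheaf of $G$ has slope at most $12gs/5$.*
2. *If $s\le4$, then $H^0(Y,G(-\delta))=H^0(Y,G\otimes\mathbb E^\vee(-\delta))=0$.*

*Proof.* Write $G=\omega_\pi^a\otimes\bigotimes_{i=1}^r\pi^*\pi_*\omega_\pi^{m_i}$, with $a+r=s$ and $m_i\in\{1,2\}$. Consider the $(r+1)$-fold fibre power of $Y$ over $\overline{\mathcal M}_g$. It is integral, and carries the nef classes $\omega_0,\dots,\omega_r$ pulled back from its factors.

A nonzero map from a line bundle $L$ to $G$ gives an effective divisor of class $a\omega_0-\mathrm{pr}_0^*L+\sum m_i\omega_i$. Intersect it with $\omega_0^{d-1}\omega_1\cdots\omega_r$. Mumford's class $\pi^*\pi_*(\psi^2)=12\lambda-\delta$ has degree $12g(g-1)/5$, so
$$\deg L\le a+\frac{\deg(12\lambda-\delta)}{2g-2}\sum m_i\le\frac{12gs}5.$$
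For a subsheaf of rank $t$, apply this to its determinant, which maps into $\bigwedge^tG\subset G^{\otimes t}$. This proves (1).

If $s\le4$, all nonzero subsheaves of $G(-\delta)$ therefore have negative degree. To prove (2), it remains to see that torsion-free quotients of $\mathbb E$ have nonnegative degree.

Let $F$ denote Frobenius. The Hasse–Witt map $F^*\mathbb E^\vee\to\mathbb E^\vee$ is an isomorphism at a rational $g$-nodal curve, so it is injective. A subsheaf of $\mathbb E^\vee$ of positive degree would thus yield subsheaves of unbounded degree. This is impossible, since $\mathbb E^\vee$ embeds in a finite sum of line bundles. ∎

## 4. A vanishing theorem

**Proposition 4.1.** *For $g\ge2$ and $m\in\{1,2\}$, we have $H^1(Y,\mathcal O(m\psi-\delta))=0$.*

We use Bogomolov instability, following the method of Mumford, Reider and, in characteristic $p$, Shepherd-Barron.

*Proof.* Put $M=\delta-m\psi$. Modulo the $\delta_i$ with $i\geq2$, we have $M=(12g-m)\psi-\eta-11\delta_1$. Hence
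$$\deg M=12g-m,\qquad(M,M)=(12g-m)^2-48g^2-73g\ge35g^2.$$
We show that every extension $0\to\mathcal O(-M)\to V\to\mathcal O\to0$ splits.

*Step 1: some Frobenius pullback of $V$ is unstable.* Choose a proper, surjective, generically étale morphism $Z\to Y$ from a smooth projective variety. It exists by [LMB, Thm. 16.6] and de Jong's alteration theorem. Since $4c_2(V)-c_1(V)^2=-M^2$, (F4) shows that some $F^{e*}V$ becomes unstable on $Z$.

Instability descends to $Y$ by the usual Galois argument. The generic stabilizer of $Y$ is trivial. Let $K'$ be a Galois closure of $k(Z)/k(Y)$. A line in $F^{e*}V\otimes K'$ defines a saturated subsheaf on every normal projective model of $K'$ mapping to $Y$. By the projection formula, its $\psi$-degree is independent of the model, and hence is Galois invariant. There is at most one destabilizing line, so that line descends to $k(Y)$. It destabilizes $F^{e*}V$ on $Y$, because divisors contracted in $Y$ have degree zero.

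*Step 2: $V$ itself is unstable.* Take $e\geq0$ minimal and put $q=p^e$. The saturated destabilizing line subsheaf of $F^{e*}V$ maps nontrivially to $\mathcal O$, because $\deg M>0$. It is therefore $\mathcal O(-D)$ with $D\geq0$.

The corresponding section $s$ of $(F^{e*}V)(D)$ vanishes only in codimension at least 2. So the second Chern class $D(D-qM)$ of this bundle is effective. We obtain
$$\deg(qM-2D)>0,\qquad(D,D)\ge q(M,D).\tag{3}$$
For $P=qM-2D$, this gives $(P,P)\ge q^2(M,M)$. By (1), $\deg P>5g$.

Suppose $e>0$. By minimality and Cartier descent, the canonical connection on $F^{e*}V$ does not preserve $\mathcal O(-D)$. The second fundamental form gives a nonzero map $\mathcal O(P)\to\Omega^1_Y\subset\Omega_{\log}$. By (2) and Lemma 3.2, $\deg P\le12g/5$, a contradiction. Thus $q=1$.

The image of $s$ in $\mathcal O(D)$ vanishes on $D$, while $s$ vanishes on no divisor. Consequently:

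$(*)$ If $i\ge1$ and $\Delta_i$ is a component of $D$, then $\mathcal O(D-M)$ has a nonzero section on a general fibre $\overline{\mathcal M}_{i,1}\times\{\rm pt\}$.

*Step 3: $\deg D=0$.* Write $N,u,j,x$ for the values of $\deg,u,j,x$ on $D$. By (F1) and Lemma 3.1,
$$j\in\mathbb Z,\qquad x\in\tfrac{2(g-1)}5\mathbb Z.$$
By (3), $2N<12g-m$. Hence $\Delta_0$ is not a component of $D$, and $u\ge0$. Also $j\ge0$. This is clear if $\Delta_1$ is not a component, and otherwise $(*)$ gives $j\ge j(M)=11$.

Combining (1) and (3) gives
$$12gu+gj-mN\le N^2-\frac{3g}{g-1}x^2-gj^2.$$
Substituting $N=u+j+x$, we rewrite this as
$$\Big(\frac{2g}{g-1}x^2-mx\Big)+\frac{(x-(g-1)j)^2}{g-1}+(g-m)j+u(12g-m-2N+u)\le0.\tag{4}$$
The last three terms are nonnegative. Thus $0\le x\le m(g-1)/(2g)$. If $x=0$, then (4) forces $j=u=0$, and so $N=0$.

If $x>0$, integrality forces $g=m=2$ and $x=2/5$. The first term of (4) is then $-4/25$, and the second is $(2/5-j)^2$. So again $j=u=0$. In genus two we have $\delta_0=10\lambda-2\delta_1$, so $D$ is numerically a combination of $\lambda,\delta_1,\psi$. The table gives $D\equiv\lambda+\delta_1-2\psi$. This has negative degree on a general fibre of $\pi$, contradicting effectivity.

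*Step 4: $D=0$.* By Step 3 and (F3), $D=\sum_{i\ge1}a_i\Delta_i$. Suppose $a_i\ge1$. On a general $\overline{\mathcal M}_{i,1}\times\{\rm pt\}$, the class $D-M$ restricts to
$$-\delta_0+\sum_{0<h<i}(a_h-1)\delta_h-(a_i-1)\psi.$$
Its normalized degree on $\overline{\mathcal M}_{i,1}$ is $-12i-(a_i-1)<0$, contradicting $(*)$. Thus $D=0$, and $s$ splits the extension. ∎

## 5. Restriction to the boundary

Fix $g$ and write $X_n=\overline{\mathcal M}_{g,n}$. For $n\ge1$, let $\pi:X_{n+1}\to X_n$ be the universal curve and $\Sigma$ the sum of its sections. The boundary of $X_{n+1}$ is $\pi^*\Delta+\Sigma$, and there is an exact sequence
$$0\to\pi^*\Omega_{\log}\to\Omega_{\log}\to\omega_\pi(\Sigma)\to0.\tag{5}$$
We have $\pi_*\mathcal O(-\Sigma)=0$. The bundle $\mathcal R=R^1\pi_*\mathcal O(-\Sigma)$ is an extension of $\mathbb E^\vee$ by $\mathcal O^{n-1}$.

Call the pairs $(0,4)$, $(1,1)$ and $(1,2)$ *exceptional*.

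**Lemma 5.1.** *Let $n\ge1$, with $n\ge4$ if $g=0$. For $q+r\le4$ and $\epsilon\in\{0,1\}$,*
$$H^0\big(X_n,\ \textstyle\bigwedge^q\Omega_{\log}\otimes\mathbb E^{\otimes r}\otimes(\mathbb E^\vee)^{\otimes\epsilon}(-\Delta)\big)=0.$$

*Proof.* For $n=1$ and $g\ge2$, use (2) and Lemma 3.2. On $\overline{\mathcal M}_{1,1}$ we have $\Omega_{\log}=\lambda^2$ and $\mathcal O(\Delta)=\lambda^{12}$, so the bundle is zero or has negative degree.

By (5) and $\pi_*\mathcal O(-\Sigma)=0$, the group for $(q,r)$ on $X_{n+1}$ vanishes if $q=0$. Otherwise it embeds in the group for $(q-1,r+1)$ on $X_n$. This gives the induction step. It also proves the case $g=0$, where $\mathbb E=0$. ∎

**Lemma 5.2.** *If $(g,n)$ is not exceptional, then $H^1(X_n,\Omega_{\log}(-\Delta))=0$.*

*Proof.* First let $g\ge2$, and let $G=\pi_*\omega_\pi^m$ on $X_0$, with $m\in\{1,2\}$. Proposition 4.1 and Leray give $H^1(X_0,G(-\Delta))=0$. This proves the case $n=0$.

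Lemma 3.2 gives $H^0(X_0,G\otimes\mathbb E^\vee(-\Delta))=0$. By Leray again, $H^1(X_1,(\pi^*G)(-\Delta))=0$. Now (2) and Proposition 4.1 prove the case $n=1$. We have also shown that $H^1(X_1,\mathbb E(-\Delta))=0$ for $g\geq2$.

For any genus and $n\ge1$, Lemma 5.1 gives
$$H^1(X_{n+1},\mathbb E(-\Delta))=H^0(X_n,\mathbb E\otimes\mathcal R(-\Delta))=0.$$
By (5), the group $H^1(X_{n+1},\Omega_{\log}(-\Delta))$ vanishes if the three groups
$$H^0(X_n,\Omega_{\log}\otimes\mathcal R(-\Delta)),\qquad H^1(X_n,\mathbb E(-\Delta)),\qquad H^0(X_n,\mathcal O(-\Delta))$$
do. We have proved this whenever $(g,n+1)$ is not exceptional. The case $(0,3)$ is trivial. ∎

A *gluing map* means one of the standard maps from $\overline{\mathcal M}_{g-1,n+2}$, or from a product of two moduli stacks, onto a boundary divisor.

**Proposition 5.3.** *Let $X=\overline{\mathcal M}_{g,n}$.*

1. *$H^0(X,\Omega^q)=0$ for $1\le q\le4$.*
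2. *$H^1(X,\mathcal O)=0$ and $\operatorname{Pic}X=\Lambda$.*
3. *If $(g,n)$ is not exceptional, a class in $H^1(X,\Omega^1)$ killed by all gluing maps is zero.*

*Proof.* Let $\Delta^{[1]}$ be the normalization of $\Delta$. Let $\Delta^{[2]}$ parametrize curves with an ordered pair of distinct nodes. Each component of these stacks has a finite étale Galois cover by a product of moduli stacks of pointed curves. Omitting finite pushforwards, we have an exact sequence
$$0\to\textstyle\bigwedge^q\Omega_{\log}\otimes\mathcal O(-\Delta)\to\Omega^q_X\to\Omega^q_{\Delta^{[1]}}\to\Omega^q_{\Delta^{[2]}}.\tag{6}$$
The last map is the difference of the two restrictions. Exactness is checked on monomial forms in normal crossing coordinates.

(1) For $n\ge1$, use induction on dimension, Künneth, (6) and Lemma 5.1. For $n=0$, pull back to $X_1$.

(2) Nontrivial $p$-torsion in $\operatorname{Pic}X$ would give a nonzero logarithmic one-form. So (1) and (F1) give $\operatorname{Pic}X=\Lambda$. The kernel of Frobenius on $H^1(X,\mathcal O)$ is $H^0(X,d\mathcal O)=0$. Thus $H^1(X,\mathcal O)=H^1(X,\mathbb Z/p)\otimes k$, which vanishes by (F1).

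(3) Let $\mathcal I$ be the image of $\Omega^1_X$ in (6). By Lemma 5.2, $H^1(\Omega^1_X)$ embeds in $H^1(\mathcal I)$. This embeds in $H^1(\Omega^1_{\Delta^{[1]}})$, since $\Delta^{[2]}$ has no global one-forms. The covers of the components of $\Delta^{[1]}$ have no global one-forms either. By Hochschild–Serre, pullback to them is injective on $H^1(\Omega^1)$. ∎

For a product of moduli stacks $W_i$, part (1) and Künneth give
$$H^1\big(\textstyle\prod W_i,\Omega^1\big)=\bigoplus H^1(W_i,\Omega^1).\tag{7}$$

## 6. The $p$-torsion

On the small étale site of $X=\overline{\mathcal M}_{g,n}$, put $\nu=\mathbb G_m/p$. There is an exact sequence
$$0\to\Lambda/p\to H^1(X,\nu)\to\mathrm{Br}(X)[p]\to0.\tag{8}$$
Let $\mathcal B\subset\mathcal Z\subset\Omega^1$ be the sheaves of exact and closed forms. Cartier theory identifies $\mathcal B$ and $\nu$ with the kernels of the surjections $C$ and $1-C$ from $\mathcal Z$ to $\Omega^1$. Moreover, $\Omega^1/\mathcal Z$ embeds in $\Omega^2$. Since $H^0(\Omega^1)=H^0(\Omega^2)=0$, we obtain natural injections
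$$H^1(X,\nu)\hookrightarrow H^1(X,\Omega^1),\qquad H^1(X,\mathcal B)\hookrightarrow H^1(X,\Omega^1).\tag{9}$$

**Lemma 6.1.** *$\mathrm{Br}(\overline{\mathcal M}_{1,n})=0$ for $n\le5$.*

*Proof.* The forgetful maps have sections, so it suffices to treat $n=5$. We use the model $\mathbb P^5$ (compare [LP]).

Embed an irreducible stable curve $(C,p_1,\dots,p_5)$ in the plane by $\mathcal O(p_1+\dots+p_4-p_5)$. No three of $p_1,\dots,p_4$ are collinear, so they determine a projective frame. This identifies the open substack of irreducible curves with an open set $U$ in the $\mathbb P^5$ of cubics through the standard frame. The set $U$ consists of the integral, at worst nodal cubics that are smooth at the four points. One recovers $p_5$ from $\mathcal O_C(1)$.

The complement of $U$ has codimension at least 2. Indeed, consider the variety of all plane cubics with four points on them. Requiring the cubic to be nonintegral or cuspidal has codimension at least 2, as does requiring one of the points to be singular. The open subset where the points form a frame is $\mathrm{PGL}_3\times\mathbb P^5$.

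By (F2), $\mathrm{Br}(\overline{\mathcal M}_{1,5})\subset\mathrm{Br}(U)=\mathrm{Br}(\mathbb P^5)=0$. ∎

A *test curve* is a map $\overline{\mathcal M}_{0,4}\to X$ or $\overline{\mathcal M}_{1,1}\to X$ obtained by attaching fixed curves to the varying one, or gluing pairs of its marked points. We call these *rational* and *elliptic* respectively. They are the F-curves of Faber and Gibney–Keel–Morrison [GKM]. On either source $H^1(\nu)=\mathbb Z/p$, so a class in $H^1(X,\nu)$ has a *degree* in $\mathbb Z/p$ on each test curve.

**Lemma 6.2.** *A class in $H^1(X,\nu)$ of degree zero on all test curves is zero.*

*Proof.* This is clear in dimension at most one. For $(1,2)$, the group has basis $\lambda,\delta_{0,\{1,2\}}$ by Lemma 6.1. The rational test curve has degrees $0,1$ on this basis, and the elliptic one detects $\lambda$. In all other cases, use induction on dimension, (7), Proposition 5.3(3) and (9). ∎

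**Proposition 6.3.** *$\mathrm{Br}(X)[p]=0$.*

*Proof.* We may assume $g\ge1$. By (8) and Lemma 6.2, it suffices to show that the degree functionals span a space of dimension at most $\rho$.

By (7) and (9), a degree functional does not change when the attached curves vary in their moduli stacks. In particular, all elliptic test curves give the same functional. We must span the rational ones by $\rho-1$ functionals.

A *weight* is a pair $(h,I)$, with genus $h\ge0$ and $I\subset\{1,\dots,n\}$. Weights with disjoint marking sets can be added. Put $e=(1,\emptyset)$ and $w=(g,\{1,\dots,n\})$.

Partition the special points of a varying rational curve into blocks, according to the connected curve attached to them. Give each block the genus and markings of that curve as its weight. A marking $i$ counts as a singleton of weight $(0,\{i\})$. Two points glued together count as a block of weight $0$. The only constraints are that singletons have nonzero weight and that
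$$\sum_{\text{blocks }J}\big(\text{weight}(J)+(|J|-1)e\big)=w.$$

Indexing by block sizes, the functionals of rational test curves are
$$T_4,\quad T_{31}(x),\quad T_{22}(x,y),\quad T_{211}(x,y),\quad T_{1111}(t,x,y,z).$$
For $T_{22}$ the arguments are the two weights. In the other cases they are the weights of the singletons. Each functional is symmetric in its arguments.

The same data with five points define a map $\overline{\mathcal M}_{0,5}\to X$. On this surface $H^1(\nu)=\operatorname{Pic}/p$, and the boundary curves satisfy $D_{12}+D_{34}\sim D_{13}+D_{24}$. Apply this to the following weighted partitions, writing weights as subscripts:
$$\{125\}_y\{34\}_x,\qquad \{125\}_z\{3\}_x\{4\}_y,\qquad \{12\}_x\{35\}_y\{4\}_z,\qquad \{12\}_t\{3\}_x\{4\}_y\{5\}_z.$$
We obtain, respectively,
$$T_{22}(x,y+e)+T_{31}(x+e)=2T_4,\tag{R1}$$
$$T_{211}(x,y)+T_{31}(x+y)=T_{31}(x)+T_{31}(y),\tag{R2}$$
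$$T_{211}(x+e,z)+T_{22}(x,y+z)=T_{31}(z)+T_{22}(x+z,y),\tag{R3}$$
$$T_{1111}(t+e,x,y,z)+T_{211}(x+y,z)=T_{211}(x,z)+T_{211}(y,z).\tag{R4}$$

Since $g\ge1$, (R4) eliminates every $T_{1111}$. If $g\ge2$, we can also eliminate every $T_{211}$: use (R3) if an argument has positive genus, and (R2) otherwise. For $g\geq2$, there are $b-1+n$ unordered pairs $\{x,w-x\}$ of nonzero weights.

*Case $g\ge3$.* Relation (R1) eliminates every $T_{22}$. It also gives $T_{31}(x)=T_{31}(w-x)$ whenever both are defined, since both equal $2T_4-T_{22}(x-e,w-x-e)$. Including $T_4$, at most $b+n=\rho-1$ functionals remain.

*Case $g=2$.* There is no $T_4$. The $T_{31}$ correspond to pairs $\{x,w-x\}$ of genera $0,2$, and the $T_{22}$ to pairs of genera $1,1$. Together they number $b-1+n=\rho-1$.

*Case $g=1$.* Only $T=T_{211}$ remains, and its arguments are disjoint nonempty sets of markings. Interchanging $x$ and $z$ in (R4) gives
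$$T(x,y)+T(x+y,z)=T(y,z)+T(x,y+z).$$
Fix a set $I$ with $|I|\ge2$ and an element $i\in I$. Modulo functionals whose arguments have smaller union, every $T(x,y)$ with $x+y=I$ equals $T(\{i\},I\smallsetminus\{i\})$. So one functional for each $I$ suffices. There are $b-1=\rho-1$ such sets. ∎

## 7. The Picard scheme and regular bases

From now on, $f:X\to\operatorname{Spec}\mathbb Z$ denotes $\overline{\mathcal M}_{g,n}$. It has a section $\sigma$, obtained by gluing copies of $(\mathbb P^1,0,1,\infty)$. By Propositions 2.1 and 6.3, $\mathrm{Br}(X_k)=0$ for every algebraically closed field $k$.

The Picard functor of $f$ is an algebraic space locally of finite type [FV, §3]. Its geometric fibres are the constant group $\Lambda$, by (F1) and Proposition 5.3(2). In particular it is unramified over $\mathbb Z$. The tautological map from the constant group scheme $\Lambda$ is therefore étale and bijective on geometric points. Hence it is an isomorphism.

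**Proposition 7.1.** *Theorem A holds when $S$ is regular and noetherian.*

*Proof.* Injectivity follows from the section.

Let $K$ be a field. Every class in $\mathrm{Br}(X_K)$ dies over a finite extension of $K$. So it has zero image in $H^0(K,R^2f_*\mathbb G_m)$ for the fppf topology. Moreover,
$$H^1_{\rm fppf}(K,\Lambda)=\operatorname{Hom}_{\rm cont}(\mathrm{Gal}_K,\Lambda)=0.$$
By Leray, the class comes from $\mathrm{Br}(K)$.

Now let $S$ be regular, noetherian and connected, and let $\alpha\in\mathrm{Br}(X_S)$. By the field case, $\alpha-f^*\sigma^*\alpha$ vanishes on the generic fibre, hence over a dense open subset of $S$. It is zero by (F2). ∎

## 8. Arbitrary bases

It remains to prove that $H^2(\mathcal O)$ vanishes. Let $\operatorname{char}k=p>0$.

**Lemma 8.1.** *Over $k$, we have $H^2(\overline{\mathcal M}_{1,1},\mathcal O)=H^2(\overline{\mathcal M}_{1,2},\mathcal O)=0$.*

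*Proof.* By Leray, it suffices to show that $H^2(\mathcal O)$ and $H^1(\lambda^{-1})$ vanish on $\overline{\mathcal M}_{1,1}$. For $p\ge5$ this stack is $\mathcal P(4,6)$, and both statements are standard. Assume $p\in\{2,3\}$.

Let $\mathcal W=[\mathbb A^5/(U\rtimes\mathbb G_m)]$ be the stack of all Weierstrass cubics. The coefficients $a_i$ have weight $i$. The coordinates $r,s,t$ on the group $U$ of unipotent substitutions have weights $2,1,3$. The cohomology of $\lambda^a$ on $\mathcal W$ is computed by the weight $a$ part of the cochain complex of $U$ with coefficients in $k[a_i]$. All generators have positive weight, so $H^i(\mathcal W,\lambda^a)=0$ for $i>0$ and $a\le0$.

The complement of $\overline{\mathcal M}_{1,1}$ is the reduced cuspidal locus $Z$. It is defined by $a_1=a_3=0$ if $p=2$, and by $b_2=b_4=0$ if $p=3$. Put $\mathcal H=\mathcal H^2_Z(\mathcal O)$, the only nonzero local cohomology sheaf. The two groups in question embed in $H^1(\mathcal W,\mathcal H)$ and $H^0(\mathcal W,\mathcal H\otimes\lambda^{-1})$.

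We have $Z=B(H\rtimes\mathbb G_m)$, where $H\subset U$ stabilizes $y^2=x^3$. Filter $\mathcal H$ by pole order. As $H$ is unipotent, this filtration refines to one whose quotients are line bundles $\lambda^a|_Z$. Each $a$ is at least the sum of the weights of the two equations of $Z$, so $a\ge4$. Thus $H^0(Z,\lambda^{a-1})=0$.

The group $H^1(Z,\lambda^a)$ consists of the primitive elements of weight $a$ in $k[H]$.

- If $p=3$, then $k[H]=k[r]/(r^3)$, and $r^2$ is not primitive.
- If $p=2$, then $k[H]=k[s,t]/(s^4,t^2)$. The weight spaces with $a\ge4$ are spanned by the monomials $s^it$ with $1\le i\le3$, one in each weight. The coproduct of $s^it$ contains $s^i\otimes t$, so it is not primitive.

Hence $H^1(Z,\lambda^a)=0$ for $a\geq4$, and the lemma follows. ∎

**Proposition 8.2.** *$H^2(X_k,\mathcal O)=0$ for all $(g,n)$.*

*Proof.* Since $H^1(\mathcal O)=0$, the kernel of Frobenius on $H^2(\mathcal O)$ is $H^1(\mathcal B)$. It vanishes for the exceptional pairs, by Lemma 8.1 and $\overline{\mathcal M}_{0,4}=\mathbb P^1$. Induction using (7), (9) and Proposition 5.3(3) shows that it always vanishes. So Frobenius is bijective on $H^2(\mathcal O)$. By Artin–Schreier theory, it suffices to prove $H^2(X_k,\mathbb Z/p)=0$.

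Let $R=W(k)[\zeta_p]$ and $\varpi=\zeta_p-1$. Proper base change identifies this group with $H^2(X_R,\mathbb Z/p)$. On the small étale site of $X_R$, consider the complex $\mathcal K=[\mathbb G_m\xrightarrow{p}\mathbb G_m]$ in degrees 0 and 1. Its cohomology sheaves are $\mathbb Z/p$, generated by $\zeta_p$, and a sheaf $\mathcal Q$ supported on $X_k$. We get an exact sequence
$$H^1(\mathcal K)\to H^0(\mathcal Q)\to H^2(X_R,\mathbb Z/p)\to H^2(\mathcal K).$$

By §7, $\mathrm{Br}(X_R)=0$ and $H^2(\mathcal K)=\Lambda/p$. This group injects into its analogue on $X_k$. Since $\zeta_p$ reduces to $1$, the last arrow is zero.

To show that the first arrow is surjective, we use the unit filtration, as in Bloch–Kato. If $v^p\equiv1\pmod\varpi$, then $v\equiv1\pmod\varpi$, and so $v^p\equiv1\pmod{\varpi^p}$. Conversely, units congruent to $1$ modulo $\varpi^p$ are étale locally $p$-th powers. Hence $\mathcal Q$ is an extension of $\nu$ by $(1+\varpi\mathcal O)/(1+\varpi^p\mathcal O)$.

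The latter sheaf is filtered by copies of $\mathcal O_{X_k}$. Since $H^0(\nu)=0$ and $H^0(\mathcal O_{X_k})=k$, every section of $\mathcal Q$ comes from $R^\times$. Such sections lift to $H^1(\mathcal K)$. Therefore $H^2(X_R,\mathbb Z/p)=0$. ∎

**Proof of Theorem B.** Combine Propositions 5.3 and 8.2 with §7. The vanishing statements in characteristic zero follow by semicontinuity. ∎

**Proof of Theorem A.** First let $S=\operatorname{Spec}R$ be strictly henselian, with residue field $\kappa$, and let $\alpha\in\mathrm{Br}(X_R)$. We show that $\alpha=0$. By a limit argument, we may assume that $R$ is a strict henselization of a finitely generated $\mathbb Z$-algebra.

Represent $\alpha$ by a $\mu_N$-gerbe over $X_R$. This is a proper algebraic stack over $R$. By Proposition 7.1, its closed fibre carries a line bundle of weight one. The obstructions to deforming this bundle lie in sums of copies of $H^2(X_\kappa,\mathcal O)=0$. By Grothendieck existence, $\alpha$ vanishes over $\widehat R$.

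By Popescu's theorem, $\alpha$ then vanishes over a smooth $R$-algebra mapping to $\widehat R$. That algebra has a $\kappa$-point, and hence an $R$-point. Thus $\alpha=0$.

Now let $S$ be arbitrary and $\alpha\in\mathrm{Br}(X_S)$. By the local case, $\alpha$ has zero image in $H^0(S,R^2f_*\mathbb G_m)$ for the étale topology. It therefore defines a torsion element of
$$H^1(S,R^1f_*\mathbb G_m)=H^1(S,\Lambda).$$
This group is torsion-free, because $H^0(S,\Lambda)\to H^0(S,\Lambda/N)$ is surjective for every $N$. Hence $\alpha$ comes from $H^2(S,\mathbb G_m)$, so $\alpha=f^*\sigma^*\alpha$ with $\sigma^*\alpha\in\mathrm{Br}(S)$. The section gives injectivity. ∎
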